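\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1.5in,bottom=1.5in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Return Times Along Sparse Random Sequences]{The Multiple Term Return Times Theorem Along Sparse Random Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain's return times theorem was extended by Rudolph to averages with any number of terms. Christ later showed that the two-term theorem holds along random sequences that grow more slowly than the squares, and left faster growth open. We prove that, almost surely, the return times theorem holds along random sequences of arbitrary polynomial growth, with any number of terms. The main ingredient is a maximal inequality for a sparse random measure modulated by an arbitrary family of bounded weights of slightly more than polynomial size. We prove it by showing that the weights selected by a near-extremizer can be partially reconstructed from a very short sample.
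\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a \emph{system} we mean a triple $(Y,\mu,T)$, where $T$ is an invertible measure-preserving transformation of a standard probability space $(Y,\mu)$. Given systems $(Y_l,\mu_l,T_l)$, functions $f_l\in L^{p_l}(\mu_l)$ and a sequence of integers $\{a_n\}$, we study the averages
\begin{equation}\label{eq:averages}
\frac1N\sum_{n\le N}f_1(T_1^{a_n}y_1)\,f_2(T_2^{a_n}y_2)\cdots f_k(T_k^{a_n}y_k).
\end{equation}
When $a_n=n$ and the functions are bounded, Birkhoff's theorem in the product system gives convergence for almost every $(y_1,\dots,y_k)$. A return times theorem asks for more: the null set in each variable must be chosen before the later systems are revealed.

To be precise, we say that a property holds \emph{universally almost everywhere} if, for every $(Y_1,\mu_1,T_1,f_1)$, there is a conull set of $y_1$ such that, for every $(Y_2,\mu_2,T_2,f_2)$, there is a conull set of $y_2$ such that, and so on up to $y_k$, the property holds. Countably many properties that hold universally almost everywhere do so simultaneously.

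The case $k=2$ of the following result is Bourgain's return times theorem \cite{B89}. The general case is due to Rudolph \cite{Rud}; see also \cite{AP,ZK}.

\begin{theorem}[Multiple Term Return Times Theorem]\label{thm:rudolph}
Let $k\ge1$ and $a_n=n$. For bounded functions $f_1,\dots,f_k$, the averages \eqref{eq:averages} converge universally almost everywhere.
\end{theorem}

It is natural to ask whether this phenomenon survives along sparse sequences. The standard random model, introduced by Bourgain \cite{B88}, is the following. Fix $0<\alpha<1$, let $\{X_n\}$ be independent Bernoulli random variables with
\[
\E X_n=\sigma_n:=n^{-\alpha},
\]
and let $a_1<a_2<\cdots$ enumerate the set $\{n:X_n=1\}$. Almost surely $a_n$ grows like $n^{1/(1-\alpha)}$. For $k=1$ the picture is well understood: almost surely, in every system and for every $f\in L^p$ with $p>1$, the averages along $\{a_n\}$ converge almost everywhere to the conditional expectation of $f$ on the invariant sets \cite{B88}.

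For $k=2$, Christ \cite[Theorem 3.4]{Christ} proved that almost surely the averages \eqref{eq:averages} converge universally almost everywhere, for $p_1>1$ and $p_2\ge2$, provided that
\[
\alpha<1/2.
\]
He remarked that the ranges of exponents in his results may not be optimal. His method is to apply the Cauchy--Schwarz inequality and exploit cancellation in products of translates of the centered selectors. The same device appears in work of Frantzikinakis, Lesigne and Wierdl \cite{FLW12}. It stops at $\alpha=1/2$, where two typical translates of the random set cease to intersect, and the range that it covers is halved each time it is iterated; see \cite[Theorems 3.1 and 3.3]{Christ}. Related maximally modulated random operators were studied by Krause and Lacey \cite{KL}, with restricted sets of frequencies. A Wiener--Wintner theorem along the primes was recently obtained in \cite{FFKLMS}.

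The exponent $1/2$ reflects a genuine obstruction. Let $q$ be prime, let $g$ be a primitive root, and consider Ruzsa's Sidon set \cite{Ruzsa}
\[
S=\{(g^u,u)\}\subseteq \Z/q\Z\times\Z/(q-1)\Z,
\]
together with the function $F(x_1,x_2)=e(g^{x_2}/q)$. By Gauss sum estimates, the nontrivial Fourier coefficients of $F$ and of the uniform measure on $S$ are $O(q^{-1/2})$. Nevertheless,
\[
F(x+t)=e(g^{x_2}t_1/q)\qquad\text{for all }t\in S,
\]
so every translate of $F$ agrees on $S$ with a character. Thus, at the density of the squares, the modulated estimate behind Christ's theorem does not follow from square-root cancellation. One has to show that a random set avoids all examples of this kind.

In this paper we remove the restriction on $\alpha$, and we do so for any number of terms.

\begin{theorem}\label{thm:main}
Let $0<\alpha<1$, and let $\{a_n\}$ be the random sequence above. With probability one, the following holds for every $k\ge1$ and all $p_1,\dots,p_k\in(1,\infty]$ with
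\[
\frac1{p_1}+\dots+\frac1{p_k}<1.
\]
For functions $f_l\in L^{p_l}(\mu_l)$, the averages \eqref{eq:averages} converge universally almost everywhere, and their limit equals
\[
\lim_{N\to\infty}\frac1N\sum_{n\le N}f_1(T_1^ny_1)\cdots f_k(T_k^ny_k).
\]
\end{theorem}

We make no attempt to go beyond the range of exponents given by H\"older's inequality. Our argument uses polynomial growth in an essential way, and it says nothing about sparser random sequences.

In view of Theorem~\ref{thm:rudolph}, Theorem~\ref{thm:main} follows from a single-scale estimate on a cyclic group, stated below as Theorem~\ref{thm:scale}. The proof of that estimate has two parts.

In the first part we argue by induction on the number of terms. Assuming the estimate for $j$ terms, we show that a weight carried by the random set can only be bad for $j$ further systems if it correlates with a member of a small deterministic family. This uses the quasipolynomial inverse theorem for the Gowers norms of Leng, Sah and Sawhney \cite{LSS}. It reduces the case of $j+1$ terms to a maximal inequality over that family, Proposition~\ref{prop:key}.

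In the second part we prove the maximal inequality, for a completely arbitrary family. We freeze the random set and keep only random signs. The maximal function chooses one weight at each point of the group, and there are far too many such choices for a union bound. We show that any choice that matters is correlated with one that can be decoded from a sample of subpolynomial length. An overview is given in Section~\ref{sec:overview}.

Combining a short sample with a union bound goes back to Maurey \cite{Pisier}. In the study of random ergodic averages it was used in \cite{FLW16}, and Burstein, Catani and Krause \cite{BCK} combined it with symmetrization and matrix concentration, as we do in Section~\ref{sec:fixed}. The origins of the other ingredients are indicated where they appear.

\subsection{Remarks on Notation}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ for a constant $C$, whose dependence on parameters is shown by subscripts when it matters. We set $e(u):=e^{2\pi iu}$. The symbols $\E_{x\in A}$ and $\Prob_{x\in A}$ refer to the uniform measure on a finite set $A$, and $L^2(A)$ is the real Hilbert space with $\langle u,v\rangle=\E_{x\in A}u(x)v(x)$.

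From Section~\ref{sec:setup} on, $M=2H$ is a large even integer and $G:=\Z/M\Z$. The variables $x,y,z$ range over $G$ unless we say otherwise. For $F:G\to\mathbb R$ we put $\tau_xF(t):=F(x+t)$ and $\Delta_hF:=F\cdot\tau_hF$. The Gowers norms are given by
\[
\|F\|_{U^s}^{2^s}:=\E_{x,h_1,\dots,h_s}\Delta_{h_1}\cdots\Delta_{h_s}F(x).
\]
We write $\varepsilon=(\varepsilon_t)_{t\in G}$ for independent Rademacher signs, independent of the selectors.

\section{Problem Setup and Reduction to a Single-Scale Estimate}\label{sec:setup}

The order of quantifiers in the return times theorem is captured by the following seminorms. For $b:G\to\mathbb R$, define
\begin{equation}\label{eq:norms}
\|b\|_{(0)}:=\Big|\sum_{t\in G}b(t)\Big|,\qquad
\|b\|_{(j+1)}:=\max_{F:G\to[-1,1]}\E_x\|b\cdot\tau_xF\|_{(j)}.
\end{equation}
Taking $F\equiv1$ shows that they increase with $j$, and all of them are at most $\sum_t|b(t)|$.

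Fix $0<\kappa<1$. We call $\sigma:G\to[0,1]$ \emph{admissible} if
\[
W:=\sum_t\sigma(t)\ge M^\kappa\qquad\text{and}\qquad\max_t\sigma(t)\le\frac{4W}M.
\]
Given independent Bernoulli variables $(X_t)_{t\in G}$ with means $\sigma(t)$, we set
\[
\rho(t):=\frac{X_t}W,\qquad\bar\rho(t):=\frac{\sigma(t)}W,\qquad\nu:=\rho-\bar\rho.
\]

\begin{theorem}\label{thm:scale}
For every $j\ge0$ there is $\vartheta_j>0$ such that, for every admissible $\sigma$,
\[
\E\|\nu\|_{(j)}\lesssim_{j,\kappa}\exp\big(-(\log M)^{\vartheta_j}\big).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:scale}]
We begin with a transference inequality. Suppose that $b$ is supported in $\{1,\dots,H\}\subseteq G$. Let $(Y,\mu,T)$ be a system, let $f:Y\to[-1,1]$ be measurable, and put $f_y(t):=f(T^ty)$ for $1\le t\le M$. If $0\le x<H$, then $b\cdot f_{T^xy}=b\cdot\tau_xf_y$. Averaging over these $x$ and using the invariance of $\mu$ gives
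\begin{equation}\label{eq:transfer}
\int\|b\cdot f_y\|_{(j)}\,d\mu(y)\le2\|b\|_{(j+1)}.
\end{equation}

Let $N_i:=\lfloor e^{\sqrt i}\rfloor$, $H_i:=N_{i+1}-N_i$ and $M_i:=2H_i$. On $\Z/M_i\Z$, put $\sigma(t):=\sigma_{N_i+t}$ for $1\le t\le H_i$, and $\sigma(t):=0$ otherwise. For large $i$ this function is admissible with $\kappa=(1-\alpha)/2$, and $\log M_i\ge\sqrt i/2$; we consider only such $i$. Let $W_i$ be its total mass, and let $\nu_i$ be the centered measure formed from the selectors $X_{N_i+t}$. By Theorem~\ref{thm:scale}, almost surely
\begin{equation}\label{eq:summable}
\sum_i\|\nu_i\|_{(k)}<\infty\qquad\text{for every }k\ge0.
\end{equation}
We fix an outcome for which \eqref{eq:summable} and Bourgain's theorem for $k=1$ both hold.

Suppose first that the $f_l$ are bounded. By multilinearity we may assume that they take values in $[-1,1]$. Applying \eqref{eq:transfer} to $f_1\circ T_1^{N_i}$ and summing in $i$, we find that, for almost every $y_1$,
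\[
\sum_i\big\|\nu_i(t)f_1(T_1^{N_i+t}y_1)\big\|_{(k-1)}<\infty.
\]
This conull set makes no reference to the later systems. We repeat the step with $f_2,\dots,f_k$. Writing $u_n:=\prod_lf_l(T_l^ny_l)$, we conclude that universally almost everywhere
\[
\frac1{W_i}\sum_{N_i<n\le N_{i+1}}(X_n-\sigma_n)u_n\longrightarrow0.
\]
The same holds with $u_n$ replaced by $1$. Since $W_i=o(\sum_{n\le N_i}\sigma_n)$, an incomplete final block is negligible, and so
\[
\sum_{n\le N}(X_n-\sigma_n)u_n=o\Big(\sum_{n\le N}\sigma_n\Big),\qquad\sum_{n\le N}X_n\sim\sum_{n\le N}\sigma_n.
\]
By Theorem~\ref{thm:rudolph}, the Ces\`aro averages of $u_n$ converge universally almost everywhere. As $\sigma_n$ decreases and $\sum\sigma_n=\infty$, summation by parts shows that the $\sigma_n$-weighted averages have the same limit. This proves the bounded case.

In general, choose $1\le q_l<p_l$ with $\sum1/q_l=1$, and put $f_l^K:=f_l\one_{\{|f_l|\le K\}}$ for $K\in\mathbb N$. The functions $|f_l|^{q_l}$ and $|f_l-f_l^K|^{q_l}$ lie in $L^r$ for some $r>1$. For almost every $y_l$, their averages along $\{a_n\}$ and along $\{n\}$ therefore converge to their conditional expectations on the invariant sets. For the second function this limit tends to zero almost everywhere as $K\to\infty$. By H\"older's inequality, replacing each $f_l$ by $f_l^K$ changes the limit points of both multiple averages by a quantity that tends to zero as $K\to\infty$. The result now follows from the bounded case.
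\end{proof}

\section{The Key Maximal Estimate}

Let $\mathcal C$ be a finite nonempty family of functions $G\to[-1,1]$, and define
\[
\|b\|_{\mathcal C}:=\max_{F:G\to[-1,1]}\E_x\max_{c\in\mathcal C}\Big|\sum_tb(t)c(t)F(x+t)\Big|.
\]
The following proposition is our main estimate. It assumes nothing about $\mathcal C$ except its size.

\begin{proposition}\label{prop:key}
Let $\sigma$ be admissible, and let $\mathcal C$ be a deterministic family with $\log|\mathcal C|\le(\log M)^{11/10}$. Then
\[
\E\|\varepsilon\rho\|_{\mathcal C}\lesssim_\kappa\exp\Big(-\frac12(\log M)^{1/10}\Big).
\]
\end{proposition}

In this section we deduce Theorem~\ref{thm:scale} from it.

\subsection{Two standard estimates}

\begin{lemma}\label{lem:basic}
Let $j\ge0$, $s\ge1$ and $b,F:G\to\mathbb R$.
\begin{enumerate}
\item There is a compact convex set $\mathcal B_j$ of functions $G\to[-1,1]$, closed under pointwise products, such that $\|b\|_{(j)}=\max_{\phi\in\mathcal B_j}\sum_tb(t)\phi(t)$ for all $b$.
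\item We have $\E_x\|b\cdot\tau_xF\|_{U^s}\le\|b\|_{U^{s+1}}\|F\|_{U^{s+1}}$ and $\|b\|_{(j)}\le M\|b\|_{U^{j+1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal B_0$ consist of the constants in $[-1,1]$. Let $\mathcal B_{j+1}$ be the convex hull of the functions $\E_x\,\phi_x\cdot\tau_xF$, where $|F|\le1$ and $\phi_x\in\mathcal B_j$ for each $x$. The formula for the seminorm follows from \eqref{eq:norms}. Closure under products follows by induction from the identity
\[
\big(\E_x\,\phi_x\cdot\tau_xF\big)\big(\E_x\,\phi'_x\cdot\tau_xF'\big)=\E_h\E_x\,(\phi_x\phi'_{x+h})\cdot\tau_x(F\cdot\tau_hF').
\]
For (2), write $\Delta_{\mathbf h}=\Delta_{h_1}\cdots\Delta_{h_s}$. By the Cauchy--Schwarz inequality,
\[
\E_x\|b\cdot\tau_xF\|_{U^s}^{2^s}=\E_{\mathbf h}\big(\E_t\Delta_{\mathbf h}b(t)\big)\big(\E_x\Delta_{\mathbf h}F(x)\big)\le\|b\|_{U^{s+1}}^{2^s}\|F\|_{U^{s+1}}^{2^s}.
\]
H\"older's inequality gives the first bound. The second follows from it by induction, since $\|b\|_{(0)}=M\|b\|_{U^1}$.
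\end{proof}

The next lemma is the inverse theorem of \cite{LSS}, with nilsequences replaced by a finite family of sets. We give the routine deduction in Appendix~\ref{app}.

\begin{lemma}\label{lem:inverse}
For every $s\ge1$ there is $A_s\ge1$ with the following property. For every $\Lambda\ge2$ there is a family $\mathcal N_s(\Lambda)$ of subsets of $G$, with $\log|\mathcal N_s(\Lambda)|\le\Lambda^{A_s}\log M$, such that every $F:G\to[-1,1]$ with $\|F\|_{U^{s+1}}\ge e^{-\Lambda}$ satisfies
\[
|\E_xF(x)\one_E(x)|\ge\exp(-\Lambda^{A_s})\qquad\text{for some }E\in\mathcal N_s(\Lambda).
\]
\end{lemma}

\subsection{An inverse theorem for weights on the random set}

We now describe the weights $b$, carried by the random set, for which $\|b\|_{(j)}$ is large. The proof replaces a function by a dual function, as in \cite{PP}. It then eliminates $b$ by comparing two orbits, in the spirit of the orthogonality criterion in the appendix to \cite{B89}.

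\begin{lemma}\label{lem:relative}
For every $j\ge0$ there is $C_j\ge1$ with the following property. For every $\Lambda\ge2$ there is a deterministic family $\mathcal E_j(\Lambda)$ of subsets of $G$, with $\log|\mathcal E_j(\Lambda)|\le\Lambda^{C_j}\log M$, such that whenever
\[
\|\nu\|_{(j)}\le\exp(-\Lambda^{C_j}),\qquad|b|\le\rho,\qquad\|b\|_{(j)}\ge e^{-\Lambda},
\]
we have $|\sum_{t\in E}b(t)|\ge\exp(-\Lambda^{C_j})$ for some $E\in\mathcal E_j(\Lambda)$.
\end{lemma}

\begin{proof}
For $j=0$, take $\mathcal E_0(\Lambda)=\{G\}$. Let $j\ge1$ and put $\eta:=e^{-\Lambda}$. Note that $\sum_t\rho(t)\le1+\|\nu\|_{(0)}\le2$.

By Lemma~\ref{lem:basic}, there are $F:G\to[-1,1]$ and $\phi_x\in\mathcal B_{j-1}$ with $\E_x\sum_tb(t)\phi_x(t)F(x+t)\ge\eta$. Define
\[
D(y):=\frac12\sum_tb(t)\phi_{y-t}(t).
\]
Then $|D|\le1$, and every function $F'$ satisfies
\begin{equation}\label{eq:dual}
\E_x\sum_tb(t)\phi_x(t)F'(x+t)=2\,\E_yD(y)F'(y).
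\end{equation}
Taking $F'=F$ gives $\E_yD(y)^2\ge\eta^2/4$. Taking $F'=D$ then gives
\[
\frac{\eta^2}2\le\sum_t\rho(t)\,\big|\E_x\phi_x(t)D(x+t)\big|.
\]
We square, apply Cauchy--Schwarz, and use that $\phi_x\phi_{x'}\in\mathcal B_{j-1}$. This yields
\[
\frac{\eta^4}8\le\E_{x,x'}\|\rho\cdot\tau_xD\cdot\tau_{x'}D\|_{(j-1)}.
\]
Now write $\rho=\nu+\bar\rho$. Since $\tau_xD\cdot\tau_{x+h}D=\tau_x(\Delta_hD)$, the contribution of $\nu$ is at most $\|\nu\|_{(j)}$. This is at most $\eta^4/16$ if $C_j$ is large. By Lemma~\ref{lem:basic}(2) and the bound $\bar\rho\le4/M$, the contribution of $\bar\rho$ is at most
\[
M\,\E_x\E_{x'}\|(\bar\rho\cdot\tau_xD)\cdot\tau_{x'}D\|_{U^j}\le4\|D\|_{U^{j+1}}.
\]
Hence $\|D\|_{U^{j+1}}\ge\eta^4/64\ge e^{-(4\Lambda+5)}$.

Put $\Lambda':=(4\Lambda+5)^{A_j}$. By Lemma~\ref{lem:inverse}, some $E\in\mathcal N_j(4\Lambda+5)$ satisfies $|\E_yD(y)\one_E(y)|\ge e^{-\Lambda'}$. By \eqref{eq:dual} with $F'=\one_E$, there is an $x$ with
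\[
\|b\cdot\one_{E-x}\|_{(j-1)}\ge e^{-\Lambda'}.
\]
If $C_j$ is large, the induction hypothesis applies to $b\cdot\one_{E-x}$ with parameter $\Lambda'$. We may therefore take $\mathcal E_j(\Lambda)$ to consist of all sets $(E-x)\cap E'$ with $x\in G$, $E\in\mathcal N_j(4\Lambda+5)$ and $E'\in\mathcal E_{j-1}(\Lambda')$. Its size is as claimed once $C_j$ is large enough.
\end{proof}

\subsection{Proof of Theorem \ref{thm:scale} conditional on Proposition \ref{prop:key}}

\begin{proof}[Proof of Theorem~\ref{thm:scale} assuming Proposition~\ref{prop:key}]
For $j=0$ we have $\E\|\nu\|_{(0)}\le W^{-1/2}$, so we may take $\vartheta_0=1/2$. Suppose that the theorem holds for $j$, and set
\[
\vartheta:=\tfrac12\min(\vartheta_j,1/10),\qquad\Lambda:=(\log M)^{\vartheta/C_j}.
\]
We may assume that $M$ is so large that $\Lambda\ge2$. Let $\mathcal C$ consist of the indicators of the sets in $\mathcal E_j(\Lambda)$, so that $\log|\mathcal C|\le(\log M)^{11/10}$.

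Let $\mathcal G$ be the event that $\|\nu\|_{(j)}\le\exp(-(\log M)^\vartheta)$. By Markov's inequality,
\[
\Prob(\mathcal G^c)\lesssim\exp\big((\log M)^\vartheta-(\log M)^{\vartheta_j}\big).
\]
On $\mathcal G$, every $b$ with $|b|\le\rho$ has $\|b\|_{(j)}\le2$. Lemma~\ref{lem:relative} therefore gives
\[
\|b\|_{(j)}\le e^{-\Lambda}+2\exp\big((\log M)^\vartheta\big)\max_{c\in\mathcal C}\Big|\sum_tb(t)c(t)\Big|.
\]
We apply this to $b=\varepsilon\rho\cdot\tau_xF$, average in $x$, and maximize over $F$. Off $\mathcal G$ we use the trivial bound $\sum_t\rho(t)$, whose second moment is at most $2$. Together with the usual symmetrization inequality, this yields
\[
\tfrac12\E\|\nu\|_{(j+1)}\le\E\|\varepsilon\rho\|_{(j+1)}\le e^{-\Lambda}+2\exp\big((\log M)^\vartheta\big)\E\|\varepsilon\rho\|_{\mathcal C}+\big(2\,\Prob(\mathcal G^c)\big)^{1/2}.
\]
By Proposition~\ref{prop:key}, the right-hand side is $O(e^{-\Lambda})$. Thus the theorem holds for $j+1$ with $\vartheta_{j+1}=\vartheta/C_j$.
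\end{proof}

\section{Reduction to a Deterministic Statement}\label{sec:fixed}

From now on we set
\[
\delta:=\exp\big(-(\log M)^{1/10}\big).
\]
We call a nonempty set $S\subseteq G$ \emph{$(\ell,K)$-mixing} if the sum of $\ell$ independent uniform elements of $S$ takes each value with probability at most $K/M$.

\begin{lemma}\label{lem:mixing}
Let $\sigma$ be admissible. Split $\{t:X_t=1\}$ into $S_0$ and $S_1$ by independent fair coins, and let $\ell:=\lceil3/\kappa\rceil$. There is $K=O_\kappa(1)$ such that, with probability $1-O_\kappa(M^{-3})$, the set $S_1$ is $(\ell,K)$-mixing and $W/4\le|S_0|,|S_1|\le W$.
\end{lemma}

\begin{proof}
Each $S_i$ contains $t$ with probability $\sigma(t)/2$, independently in $t$. Put $\theta(\xi):=\sum_t\bar\rho(t)e(\xi t/M)$. By Bernstein's inequality and a union bound, with the stated probability we have the bounds on $|S_i|$, as well as
\[
\Big|\sum_{t\in S_1}e(\xi t/M)-\frac W2\theta(\xi)\Big|\le WM^{-\kappa/3}\qquad\text{for all }\xi\in G.
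\]
Hence $|\E_{t\in S_1}e(\xi t/M)|\le2|\theta(\xi)|+4M^{-\kappa/3}$. We also have $|\theta|\le1$ and $\sum_\xi|\theta(\xi)|^2=M\sum_t\bar\rho(t)^2\le4$. It follows that $\sum_\xi|\E_{t\in S_1}e(\xi t/M)|^\ell\lesssim_\kappa1$, and Fourier inversion completes the proof.
\end{proof}

Suppose that for each $x\in G$ we are given a function $c_x:S_1\to[-1,1]$ and a vector $v_x\in L^2(S_0)$. For signs $\varepsilon:S_0\to\{-1,1\}$, define
\begin{equation}\label{eq:form}
B_\varepsilon(c,v):=\E_z\,\E_{t\in S_1}\E_{t'\in S_0}\,\varepsilon_{t'}\,c_{z+t'}(t)\,v_{z+t}(t').
\end{equation}
The next proposition involves no randomness.

\begin{proposition}\label{prop:structure}
Fix $\ell$ and $K$. There is an integer $Q=M^{o(1)}$, depending only on $M,\ell,K$, for which the following holds. Let $S_0\subseteq G$ be nonempty and let $S_1\subseteq G$ be $(\ell,K)$-mixing. Let $\mathcal C$ be a family of functions $S_1\to[-1,1]$, and let $\mathcal V$ be a subset of the unit ball of $L^2(S_0)$, with
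\[
\log|\mathcal C|,\ \log|\mathcal V|\le2(\log M)^{11/10}.
\]
Then there is a family $\mathcal P(\mathcal C,\mathcal V)$ of at most $e^Q$ maps $\pi:G\to\mathcal V$ with the following property. For all $c:G\to\mathcal C$, $v:G\to\mathcal V$ and $\varepsilon:S_0\to\{-1,1\}$ with $B_\varepsilon(c,v)\ge\delta$, some $\pi\in\mathcal P(\mathcal C,\mathcal V)$ satisfies
\[
\E_x\langle v_x,\pi_x\rangle^2\ge1/Q.
\]
\end{proposition}

The point is that $\mathcal P(\mathcal C,\mathcal V)$ does not depend on $\varepsilon$, and that the logarithm of its size is much smaller than the number of signs. We will combine it with the following form of \cite[Theorem 1.5]{Tropp}: if $U_1,\dots,U_m$ are fixed $M\times M$ matrices of operator norm at most $A$, then
\begin{equation}\label{eq:tropp}
\Prob\Big(\Big\|\frac1m\sum_{i\le m}\varepsilon_iU_i\Big\|_{\mathrm{op}}\ge\frac1A\Big)\le2M\exp\Big(-\frac m{2A^4}\Big).
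\end{equation}

\subsection{Proof of Proposition \ref{prop:key} conditional on Proposition \ref{prop:structure}}

\begin{proof}[Proof of Proposition~\ref{prop:key} assuming Proposition~\ref{prop:structure}]
We replace $\mathcal C$ by $\mathcal C\cup(-\mathcal C)$. Choosing the maximizing weight $c_x\in\mathcal C$ at each point $x$, and applying Cauchy--Schwarz, gives
\[
\|\varepsilon\rho\|_{\mathcal C}^2\le\max_{c:G\to\mathcal C}\E_y\Big(\sum_t\varepsilon_t\rho(t)c_{y-t}(t)\Big)^2.
\]
We expand the square. The diagonal has expectation at most $1/W$. In the splitting of Lemma~\ref{lem:mixing}, an ordered pair of distinct selected points $(t,t')$ lies in $S_1\times S_0$ with probability $1/4$. Substituting $y=z+t+t'$, we obtain
\begin{equation}\label{eq:decoupled}
\E\|\varepsilon\rho\|_{\mathcal C}^2\le\frac1W+4\,\E\Big[\frac{|S_0||S_1|}{W^2}\max_{c:G\to\mathcal C}B_\varepsilon(c',c|_{S_0})\Big],
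\end{equation}
where $c'_x(t):=\varepsilon_tc_x(t)$ for $t\in S_1$. The expression in brackets never exceeds $M^2$.

Fix $S_0$ and $S_1$ as in Lemma~\ref{lem:mixing}, and fix the signs on $S_1$. We claim that, with probability $1-O_\kappa(M^{-3})$ over the signs on $S_0$,
\begin{equation}\label{eq:claim}
\max_{c:G\to\mathcal C}B_\varepsilon(c',c|_{S_0})\le3\delta.
\end{equation}
Given the claim, the right-hand side of \eqref{eq:decoupled} is $O_\kappa(\delta)$, which proves the proposition.

We prove \eqref{eq:claim} by an energy decrement, as in \cite{FK}. Let $\mathcal C':=\{\varepsilon w|_{S_1}:w\in\mathcal C\}$. We build a tree of depth $Q$ whose nodes are sequences $(\pi^1,\dots,\pi^i)$ of maps from $G$ to the unit ball of $L^2(S_0)$. At such a node, for $x\in G$ and $w\in\mathcal C$, let $r(x,w)$ be the vector obtained from $w|_{S_0}$ by successively applying the operations
\[
v\longmapsto v-\langle v,\pi^a_x\rangle\pi^a_x,\qquad a=1,\dots,i.
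\]
Each operation decreases $\|v\|^2$ by at least $\langle v,\pi_x^a\rangle^2$. Hence the set $\mathcal V$ of all $r(x,w)$ lies in the unit ball, and $|\mathcal V|\le M|\mathcal C|$. The children of the node are obtained by appending a map from $\mathcal P(\mathcal C',\mathcal V)$. At most $e^{Q^2+1}$ maps occur in the tree, and the tree does not depend on the signs on $S_0$.

Put $A:=Q/\delta=M^{o(1)}$. For a map $\pi$ in the tree, let $\pi_x^\flat:=\pi_x\one_{\{|\pi_x|\le A\}}$, so that $\E_{t'\in S_0}|\pi_x(t')-\pi_x^\flat(t')|\le1/A$. For $t'\in S_0$, the operator
\[
U_{t'}F(x):=\pi_x^\flat(t')F(x+t')
\]
on $L^2(G)$ has norm at most $A$. We have $|S_0|\ge M^\kappa/4$. By \eqref{eq:tropp} and a union bound, with probability $1-O_\kappa(M^{-3})$ every $\pi$ in the tree satisfies $\|\E_{t'\in S_0}\varepsilon_{t'}U_{t'}\|_{\mathrm{op}}\le1/A$. On this event,
\begin{equation}\label{eq:small}
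\E_x\big|\E_{t'\in S_0}\varepsilon_{t'}\pi_x(t')F(x+t')\big|\le2/A
\end{equation}
for all such $\pi$ and all $F:G\to[-1,1]$.

Now take any $c:G\to\mathcal C$, and descend the tree from the root. At the current node put $v_x:=r(x,c_x)$. If $B_\varepsilon(c',v)<\delta$, stop. Otherwise move to the child supplied by Proposition~\ref{prop:structure}. Each move decreases $\E_x\|v_x\|^2$ by at least $1/Q$, so we stop after $i\le Q$ moves. At that point
\[
c_x|_{S_0}=v_x+\sum_{a\le i}\lambda_a(x)\pi_x^a,\qquad|\lambda_a(x)|\le1.
\]
Let $F(y):=\E_{t\in S_1}c'_{y-t}(t)$, so that $|F|\le1$. Substituting $x=z+t$ in \eqref{eq:form}, we see that every $u:G\to L^2(S_0)$ satisfies
\[
B_\varepsilon(c',u)=\E_x\E_{t'\in S_0}\varepsilon_{t'}u_x(t')F(x+t').
\]
By \eqref{eq:small}, each of the terms $\lambda_a\pi^a$ contributes at most $2/A$. Therefore $B_\varepsilon(c',c|_{S_0})\le\delta+2Q/A=3\delta$, which is \eqref{eq:claim}.
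\end{proof}

It remains to prove Proposition~\ref{prop:structure}.

\section{Overview of the Proof of Proposition \ref{prop:structure}}\label{sec:overview}

The form \eqref{eq:form} can be written as
\[
B_\varepsilon(c,v)=\E_z\E_{t\in S_1}\langle u_{z,t},v_{z+t}\rangle,\qquad u_{z,t}(t'):=\varepsilon_{t'}c_{z+t'}(t).
\]
Since $\mathcal V$ is small, a short sample of points $t'$ suffices to estimate all the inner products $\langle u_{z,t},v\rangle$ with $v\in\mathcal V$. The values of $u_{z,t}$ on this sample are determined, for every $t$ at once, by the few weights $c_{z+t'}$ and the corresponding signs. So a short description gives us partial knowledge of $v$ on the whole translate $z+S_1$.

We would like to repeat this in $\ell$ successive directions. That would give partial knowledge of $v$ on $z+S_1+\dots+S_1$, which is a positive proportion of $G$. The length of the description is multiplied by only $M^{o(1)}$ in each direction, while the number of points reached is multiplied by up to $|S_1|$. This is how we pass the exponent $1/2$.

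The difficulty is that our partial knowledge consists of a vector that is weakly correlated with $v_{z+t}$, and weak correlation is not transitive. We therefore first convert correlation into equality. Lemma~\ref{lem:hubs} attaches a short list of \emph{hubs} to each vector of $\mathcal V$, so that correlated vectors have a hub in common. One can then label each point $x$ by a hub $\Pi(x)$, correlated with $v_x$, in such a way that the short description predicts $\Pi(z+t)$ exactly for many $t$.

Exact predictions can be iterated, even when most of them are wrong and we do not know which. This is the content of Lemma~\ref{lem:propagation}. It produces a map with a short description that agrees with $\Pi$ on a proportion $M^{-o(1)}$ of the group, and this map is the required $\pi$.

\section{Common Hubs and a Sampling Principle}

\subsection{Common hubs}

The first lemma is related to the graph decompositions of Arora, Barak and Steurer \cite{ABS}, and to the passage from local to global correlation in \cite{BRS}.

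\begin{lemma}\label{lem:hubs}
Let $\mathcal V$ be a set of $n$ vectors in the unit ball of a real Hilbert space. Let $0<\eta\le1/2$, and let $r\ge2$ be an integer. There is an integer $L$ with
\[
\log L\lesssim\frac{\log n}r+r^2\log\frac1\eta+\log\log(3n),
\]
and there are lists $\mathcal L(v)\subseteq\mathcal V$ of size at most $L$, with the following property. Whenever $v,v'\in\mathcal V$ and $\langle v,v'\rangle\ge\eta$, some $d\in\mathcal L(v)\cap\mathcal L(v')$ satisfies $|\langle v,d\rangle|\ge1/L$.
\end{lemma}

\begin{proof}
Set
\[
\theta:=\eta^{2r^2}n^{-1/r},\qquad\beta:=\theta^4n^{-4/r}/16.
\]
Let $E$ be any nonempty set of ordered pairs $(v,v')$ with $\langle v,v'\rangle\ge\eta$. We claim that there are $d\in\mathcal V$ and sets $U,U'$, consisting of first and second coordinates of pairs in $E$ respectively, such that $|\langle v,d\rangle|\ge\theta/2$ for all $v\in U$ and
\begin{equation}\label{eq:block}
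|E\cap(U\times U')|\ge\beta\,\big|\{(v,v')\in E:v\in U\text{ or }v'\in U'\}\big|>0.
\end{equation}

Let $(v,v')$ be uniform in $E$, and put $p:=2r/(r+1)$, with conjugate exponent $p'=2r/(r-1)$. Choose $f,g\ge0$ maximizing $\E f(v)g(v')$ subject to $\E f(v)^p=\E g(v')^p=1$. The maximum $\lambda$ is at least $1$. By the case of equality in H\"older's inequality,
\[
\E[g(v')\mid v]=\lambda f(v)^{p-1},\qquad\E[f(v)\mid v']=\lambda g(v')^{p-1}.
\]
Let $\mathbb Q$ be the probability measure on $E$ with density $f(v)g(v')/\lambda$. Its marginals $\mathbb Q_1$ and $\mathbb Q_2$ then have densities $f^p$ and $g^p$ with respect to the original marginals. For $a,b\ge0$, maximality applied to $af$ and $bg$ gives
\[
\E_{\mathbb Q}\,a(v)b(v')\le\|a\|_{L^p(\mathbb Q_1)}\|b\|_{L^p(\mathbb Q_2)}.
\]
Thus the operator $Pb(v):=\E_{\mathbb Q}[b(v')\mid v]$ and its adjoint are contractions from $L^p$ to $L^{p'}$. For $q\ge p$ we have $|Pb|^{q/p}\le P(|b|^{q/p})$, and likewise for $P^*$. So both operators are also contractions from $L^q$ to $L^{qp'/p}$. Since $p'/p\ge1+2/r$, it follows that
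\[
T:=(PP^*)^{r^2}
\]
is a contraction from $L^2(\mathbb Q_1)$ to $L^r(\mathbb Q_1)$.

Let $\mathbf v$ denote the identity map on $\mathcal V$, viewed as a vector-valued function. It has norm at most $1$ for either marginal. Since $\E_{\mathbb Q}\langle v,v'\rangle\ge\eta$, we have $\langle PP^*\mathbf v,\mathbf v\rangle=\|P^*\mathbf v\|^2\ge\eta^2$. As $PP^*$ is positive semidefinite, the spectral theorem and H\"older's inequality give $\langle T\mathbf v,\mathbf v\rangle\ge\eta^{2r^2}$. In terms of the functions $h_d(v):=\langle v,d\rangle$, this says that
\[
\sum_d\mathbb Q_1(d)\,Th_d(d)\ge\eta^{2r^2}.
\]
By Jensen's inequality,
\[
\eta^{2r^3}\le\sum_d\mathbb Q_1(d)|Th_d(d)|^r\le\sum_d\|Th_d\|_{L^r(\mathbb Q_1)}^r\le n\max_d\|h_d\|_{L^2(\mathbb Q_1)}^r.
\]
Hence some $d$ has $\|h_d\|_{L^2(\mathbb Q_1)}\ge\theta$, and the set $V:=\{v:|h_d(v)|\ge\theta/2\}$ satisfies $\mathbb Q_1(V)\ge\theta^2/2$.

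We return to the uniform measure on $E$, and abbreviate $f=f(v)$ and $g=g(v')$. Then $\E[\one_V(v)fg]=\lambda\mathbb Q_1(V)\ge\theta^2/2$. Since $|E|\le n^2$, we have $f^p\le n^2$, and so $\E f^2\le\max f^{2-p}\le n^{2/r}$. The same holds for $g$. Thus $Z:=\E\max(f,g)^2\le2n^{2/r}$, and Cauchy--Schwarz gives
\[
\E\big[\one_V(v)\min(f,g)^2\big]\ge\frac{\theta^4}{4Z}\ge\beta Z.
\]
Writing both sides as integrals over level sets, we find $s>0$ with
\[
\Prob\big(v\in V,\ \min(f,g)^2>s\big)\ge\beta\,\Prob\big(\max(f,g)^2>s\big)>0.
\]
The claim follows with $U=V\cap\{f^2>s\}$ and $U'=\{g^2>s\}$.

We now construct the lists in rounds. Call a pair \emph{covered} once its two lists share a vector $d$ with $|\langle v,d\rangle|\ge\theta/2$. A round begins with the set $E$ of uncovered pairs with $\langle v,v'\rangle\ge\eta$. We apply the claim and add $d$ to the lists of all vectors in $U\cup U'$. We then set aside every pair with $v\in U$ or $v'\in U'$, and repeat with the remaining pairs until none is left.

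During a round, each vector belongs to at most one set $U$ and at most one set $U'$, so each list grows by at most two. By \eqref{eq:block}, the round covers at least a proportion $\beta$ of the pairs with which it began. After $\lfloor2\beta^{-1}\log n\rfloor+1$ rounds all pairs are covered. We may take $L=\lceil4\beta^{-1}\log(3n)\rceil$.
\end{proof}

\subsection{Sampling}

We will use the following consequence of Hoeffding's inequality. Given $n$ functions on a finite set, each bounded by $A$ in absolute value, there is a sequence of $O(A^2\eta^{-2}\log(2n))$ points on which the average of each function is within $\eta$ of its true average. Any longer length works as well.

The proof of the next lemma is similar to the list decoding of tensor product codes in \cite{GGR}, although our family $\Gamma$ need not have any minimum distance. Propagating local relations across iterated sumsets is also reminiscent of Walsh's pyramids \cite{Walsh}.

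\begin{lemma}\label{lem:propagation}
For all $\ell$ and $K$ there is a constant $C$ for which the following holds. Let $S\subseteq G$ be $(\ell,K)$-mixing, let $\Sigma$ be a finite set, let $\Gamma$ be a family of functions $S\to\Sigma$, and let $R\ge\max(2,\log M,\log|\Gamma|)$. Then there is a family $\mathcal P$ of at most $\exp(R^C)$ maps $G\to\Sigma$ with the following property.

Suppose that $E\subseteq G$, $\Pi:E\to\Sigma$ and $\gamma_z\in\Gamma$, $z\in G$, satisfy
\[
\Prob_{z\in G,\,t\in S}\big(z+t\in E\text{ and }\gamma_z(t)=\Pi(z+t)\big)\ge1/R.
\]
Then some $\pi\in\mathcal P$ agrees with $\Pi$ on at least $R^{-C}M$ points of $E$.
\end{lemma}

\begin{proof}
Let $E'$ be the set of $y\in E$ such that
\begin{equation}\label{eq:popular}
\Prob_{t\in S}\big(\gamma_{y-t}(t)=\Pi(y)\big)\ge\frac1{2R}.
\end{equation}
Say that a symbol is \emph{correct at $y$} if $y\in E'$ and the symbol equals $\Pi(y)$. For $\mathbf t\in S^j$, write $\Sigma\mathbf t$ for the sum of its coordinates.

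We construct families $\Gamma_j$ of functions $S^j\to\Sigma$ and numbers $\eta_j$, depending only on $S,\Gamma,R$, with
\[
\log|\Gamma_j|\le R^{O_j(1)},\qquad\eta_j\ge R^{-O_j(1)}.
\]
They will have the property that, for suitable choices of $\gamma_z^j\in\Gamma_j$,
\begin{equation}\label{eq:induct}
\Prob_{z\in G,\,\mathbf t\in S^j}\big(\gamma^j_z(\mathbf t)\text{ is correct at }z+\Sigma\mathbf t\big)\ge\eta_j.
\end{equation}
For $j=1$ we take $\Gamma_1=\Gamma$ and $\eta_1=1/(2R)$.

Assume \eqref{eq:induct} for $j$. Choose $z\in G$, $\mathbf t\in S^j$ and $t\in S$ independently and uniformly, and put $y:=z+\Sigma\mathbf t+t$. Then $y,\mathbf t,t$ are also independent and uniform, and
\[
z+t=y-\Sigma\mathbf t,\qquad z+\Sigma\mathbf t=y-t.
\]
Conditioning on $y$ and using \eqref{eq:popular} and \eqref{eq:induct}, we get
\begin{equation}\label{eq:both}
\Prob\big(\gamma_{z+t}^j(\mathbf t)\text{ and }\gamma_{z+\Sigma\mathbf t}(t)\text{ are both correct at }y\big)\ge\beta:=\frac{\eta_j}{2R}.
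\end{equation}

Fix $z$ and let $J:=\lceil4/\beta\rceil$. For $\gamma\in\Gamma$ and $\mathbf t\in S^j$, define
\[
A(\gamma,\mathbf t):=\{t\in S:\gamma(t)=\gamma_{z+t}^j(\mathbf t)\}.
\]
There are at most $M^j|\Gamma|^{J+1}$ sets of the form
\begin{equation}\label{eq:sets}
A(\gamma,\mathbf t)\setminus\bigcup_{i\le J}A(\gamma^{(i)},\mathbf t),\qquad\gamma,\gamma^{(1)},\dots,\gamma^{(J)}\in\Gamma.
\end{equation}
Choose a sample $t_1,\dots,t_m\in S$, of a fixed length $m=R^{O_j(1)}$, which estimates the density in $S$ of each of them to within $\beta/4$.

For each $\mathbf t$, select $\gamma^{(1)}_{\mathbf t},\dots,\gamma_{\mathbf t}^{(J)}\in\Gamma$ greedily. At each step we take the $\gamma$ for which $A(\gamma,\mathbf t)$ contains the most terms of the sample that are not yet covered, breaking ties by a fixed order on $\Gamma$. At the end, no $\gamma$ covers more than $m/J$ new terms, since otherwise each of the $J$ steps would have done so. For these selections, every set \eqref{eq:sets} therefore has density at most $\beta/2$.

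We apply this with $\gamma=\gamma_{z+\Sigma\mathbf t}$. On the event in \eqref{eq:both} we have $t\in A(\gamma,\mathbf t)$. If also $t\in A(\gamma^{(i)}_{\mathbf t},\mathbf t)$, then $\gamma_{\mathbf t}^{(i)}(t)=\gamma^j_{z+t}(\mathbf t)$ is correct at $y$. Letting $z$ vary again, we conclude that with probability at least $\beta/2$ one of the $J$ symbols $\gamma_{\mathbf t}^{(i)}(t)$ is correct at $y$. For a suitable fixed $i$, the functions
\[
\gamma_z^{j+1}(\mathbf t,t):=\gamma_{\mathbf t}^{(i)}(t)
\]
thus satisfy \eqref{eq:induct} with $\eta_{j+1}:=\beta/(2J)$.

The greedy selection reads only the values $\gamma_{z+t_a}^j(\mathbf t)$ for $a\le m$. Hence the whole function $\gamma_z^{j+1}$ is determined by the index $i$, the $m$ sample points, and $m$ elements of $\Gamma_j$. Let $\Gamma_{j+1}$ consist of the functions produced by the same procedure from all possible such data. Then
\[
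\log|\Gamma_{j+1}|\le\log J+m\big(\log M+\log|\Gamma_j|\big)\le R^{O_j(1)},
\]
which completes the induction.

Finally, take $j=\ell$, and fix $z$ for which the probability in \eqref{eq:induct}, taken over $\mathbf t$ alone, is at least $\eta_\ell$. For each $x$, list in a fixed order the symbols that $\gamma_z^\ell(\mathbf t)$ takes with conditional probability at least $\eta_\ell/2$, given $z+\Sigma\mathbf t=x$. The list has at most $2/\eta_\ell$ entries, and it is empty if the condition is impossible.

With probability at least $\eta_\ell/2$, the list at $x=z+\Sigma\mathbf t$ contains a symbol that is correct at $x$. Since $S$ is mixing, this happens for at least $\eta_\ell M/(2K)$ points $x$. For at least $\eta_\ell^2M/(4K)$ of them, the correct symbol occupies the same position in the list. Let $\pi(x)$ be the symbol in that position, or a fixed default if there is none. The map $\pi$ is determined by $z$, by $\gamma_z^\ell\in\Gamma_\ell$ and by the position. We let $\mathcal P$ be the family of all maps obtained from such data.
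\end{proof}

\section{Proof of Proposition \ref{prop:structure}}

We apply Lemma~\ref{lem:hubs} to $\mathcal V$ with
\[
\eta:=\delta^2/32,\qquad r:=\lceil(\log M)^{1/5}\rceil.
\]
This gives lists $\mathcal L(v)$ and an integer $L$, which we may take to depend only on $M$, with $\log L\lesssim(\log M)^{9/10}$. In particular $L=M^{o(1)}$. We also fix an order on $\mathcal V$.

Let $c,v,\varepsilon$ satisfy $B_\varepsilon(c,v)\ge\delta$. For $z\in G$ and $t\in S_1$, define $u_{z,t}:S_0\to[-1,1]$ by
\[
u_{z,t}(t'):=\varepsilon_{t'}c_{z+t'}(t).
\]
Call $(z,t)$ \emph{good} if $\langle u_{z,t},v_{z+t}\rangle\ge\delta/2$. These inner products are at most $1$ and their average is at least $\delta$. So at least a proportion $\delta/2$ of the pairs are good.

\subsection{Decoding from a sample}

For $w\in\mathcal V$, put $w^\flat:=w\one_{\{|w|\le16/\delta\}}$, so that $\E_{t'\in S_0}|w(t')-w^\flat(t')|\le\delta/16$. There are at most $M^2|\mathcal V|$ functions $u_{z,t}w^\flat$, and each is bounded by $16/\delta$. Hence there is a sample $t_1',\dots,t_m'\in S_0$, of a fixed length $m=O(\delta^{-4}\log^2M)$, such that
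\[
\Big|\frac1m\sum_{a\le m}u_{z,t}(t_a')w^\flat(t_a')-\langle u_{z,t},w\rangle\Big|\le\frac\delta8\qquad\text{for all }z,t,w.
\]
Let $\mathcal V_{z,t}$ be the set of $w\in\mathcal V$ for which the sample average is at least $3\delta/8$. Every $w\in\mathcal V_{z,t}$ satisfies $\langle u_{z,t},w\rangle\ge\delta/4$. If $(z,t)$ is good, then $v_{z+t}\in\mathcal V_{z,t}$.

Using the fixed order, greedily choose a maximal subset $\{w_1,\dots,w_I\}$ of $\mathcal V_{z,t}$ whose pairwise inner products are less than $\eta$. Then
\[
\Big(\frac{I\delta}4\Big)^2\le\Big\|\sum_{i\le I}w_i\Big\|^2\le I+\frac{I^2\delta^2}{32},
\]
and so $I\le32/\delta^2$. By maximality, every $w\in\mathcal V_{z,t}$ has $\langle w,w_i\rangle\ge\eta$ for some $i$. This includes the $w_i$ themselves, since $\|w_i\|\ge\delta/4$.

Concatenating $\mathcal L(w_1),\dots,\mathcal L(w_I)$ gives a list $\mathcal L_{z,t}$ with at most $J:=\lceil32L/\delta^2\rceil$ entries. By Lemma~\ref{lem:hubs}, for every good pair $(z,t)$ there is
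\begin{equation}\label{eq:common}
d\in\mathcal L_{z,t}\cap\mathcal L(v_{z+t})\qquad\text{with}\qquad|\langle v_{z+t},d\rangle|\ge1/L.
\end{equation}

For $i\le J$, let $\gamma_{z,i}(t)$ be the $i$-th entry of $\mathcal L_{z,t}$, or a fixed default if there is none. The function $\gamma_{z,i}:S_1\to\mathcal V$ is determined by $i$ and the $m$ triples
\[
\big(t_a',\ \varepsilon_{t_a'},\ c_{z+t_a'}\big)\in S_0\times\{-1,1\}\times\mathcal C.
\]
Let $\Gamma$ consist of the functions produced by the same procedure from all possible such data. This family does not depend on $c$, $v$ or $\varepsilon$, and
\[
\log|\Gamma|\le\log J+m\big(\log(2M)+\log|\mathcal C|\big)=M^{o(1)}.
\]

\subsection{Conclusion}

The vector $d$ in \eqref{eq:common} has a position $i\le J$ in $\mathcal L_{z,t}$ and a position $i'\le L$ in $\mathcal L(v_{z+t})$. By the pigeonhole principle, one choice of $(i,i')$ works for at least a proportion $\delta/(2JL)$ of all pairs $(z,t)$.

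Let $E$ be the set of $x$ for which $\mathcal L(v_x)$ has an $i'$-th entry $\Pi(x)$, and this entry satisfies $|\langle v_x,\Pi(x)\rangle|\ge1/L$. Then
\[
\Prob_{z\in G,\,t\in S_1}\big(z+t\in E\text{ and }\gamma_{z,i}(t)=\Pi(z+t)\big)\ge\frac\delta{2JL}.
\]
Fix $R=M^{o(1)}$, depending only on $M$, which exceeds $2JL/\delta$, $\log M$ and $\log|\Gamma|$. Let $\mathcal P(\mathcal C,\mathcal V)$ be the family that Lemma~\ref{lem:propagation} provides for $S=S_1$, $\Sigma=\mathcal V$, $\Gamma$ and $R$. It does not depend on $c$, $v$ or $\varepsilon$, and it has at most $\exp(R^C)$ members. One of them, $\pi$, agrees with $\Pi$ on at least $R^{-C}M$ points of $E$. Therefore
\[
\E_x\langle v_x,\pi_x\rangle^2\ge R^{-C}L^{-2}.
\]
Proposition~\ref{prop:structure} follows with $Q:=\lceil R^CL^2\rceil=M^{o(1)}$. This completes the proofs of Proposition~\ref{prop:key}, Theorem~\ref{thm:scale} and Theorem~\ref{thm:main}.\qed

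\appendix

\section{A Finite Form of the Inverse Theorem}\label{app}

In this appendix we prove Lemma~\ref{lem:inverse}. All constants may depend on $s$. We use the following result.

\begin{theorem}[{\cite[Theorem 1.2]{LSS}}]\label{thm:LSS}
Let $0<\eta<1/2$, and let $f:\{1,\dots,H\}\to\mathbb C$ satisfy $|f|\le1$ and $\|f\|_{U^{s+1}[H]}\ge\eta$. Then there are
\[
d\le\log(1/\eta)^{O(1)},\qquad Q\le\exp\big(\log(1/\eta)^{O(1)}\big),
\]
a nilmanifold $\mathsf N/\mathsf L$ of degree $s$, dimension $d$ and complexity at most $Q$, a polynomial sequence $g$ in $\mathsf N$, and a function $\Phi$ on $\mathsf N/\mathsf L$ of Lipschitz norm at most $Q$, such that
\[
\big|\E_{1\le n\le H}f(n)\overline{\Phi(g(n)\mathsf L)}\big|\ge1/Q.
\]
\end{theorem}

Here the norm $U^{s+1}[H]$ is defined by averaging over the cubes contained in $\{1,\dots,H\}$, and the Lipschitz norm includes the supremum norm. We recall the remaining conventions from \cite{GT12,LSS}. The group has a filtration $\mathsf N=\mathsf N_0=\mathsf N_1\supseteq\dots\supseteq\mathsf N_{s+1}=\{1\}$. It also has an adapted Mal'cev basis $Z_1,\dots,Z_d$, whose structure constants are rationals of height at most $Q$. The coordinates
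\[
\psi\big(\exp(u_1Z_1)\cdots\exp(u_dZ_d)\big):=(u_1,\dots,u_d)
\]
identify $\mathsf L$ with $\Z^d$, and $\psi^{-1}([0,1)^d)$ is a fundamental domain. The distance from $h\mathsf L$ to $h'\mathsf L$ is at most $\|\psi(h'h^{-1})\|_\infty$.

\begin{proof}[Proof of Lemma~\ref{lem:inverse}]
By the triangle inequality, the restriction of $F$ to one of the arcs $\{1,\dots,H\}$ and $\{H+1,\dots,2H\}$ has $U^{s+1}$ norm at least $e^{-\Lambda}/2$. After translating, we may assume that it is the first. A congruence $n_1-n_2-n_3+n_4\equiv0\pmod M$ within this arc is an equality, so the cubes of $G$ that lie in the arc are cubes in $\Z$. There are at most $M^{s+2}$ of them. Hence $\|F\|_{U^{s+1}[H]}\ge e^{-\Lambda}/2$.

We apply Theorem~\ref{thm:LSS}. We have $d\le\Lambda^{O(1)}$, and we may take $Q\ge d+2$ to be an integer, depending only on $\Lambda$ and $s$, with $\log Q\le\Lambda^{O(1)}$.

Call a polynomial map in $O(d)$ variables \emph{tame} if its degree is $O(1)$ and its coefficients are at most $Q^{O(1)}$. Boundedly many compositions preserve tameness. By the Baker--Campbell--Hausdorff formula, $u\mapsto\log\psi^{-1}(u)$ is tame. It has the form $\sum u_iZ_i$ plus a correction whose coordinates at each level of the filtration depend only on the $u_i$ at earlier levels. Its inverse is therefore obtained by $s$ substitutions and is tame too. Consequently multiplication, inversion and $(h,n)\mapsto h^n$ are tame in the coordinates $\psi$.

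By \cite[Lemma A.1]{GT10}, we can write
\[
g(n)=g_0\,g_1^{\binom n1}\cdots g_s^{\binom ns},\qquad g_i\in\mathsf N_i.
\]
For $i=0,\dots,s$ in turn, choose $\gamma_i\in\mathsf L\cap\mathsf N_i$ with $\psi(g_i\gamma_i)\in[0,1)^d$, and replace $g(n)$ by the polynomial sequence $g(n)\gamma_i^{\binom ni}$. This does not change the orbit $g(n)\mathsf L$. It preserves $g(0),\dots,g(i-1)$, and hence $g_0,\dots,g_{i-1}$, and it replaces $g_i$ by $g_i\gamma_i$. We may thus assume that $\psi(g_i)\in[0,1)^d$ for all $i$.

Let $C$ be a large integer. Round the coordinates of the $g_i$ down to multiples of $(HQ)^{-C}$, and let $g'$ be the resulting sequence. By tameness, $g(n)\mathsf L$ and $g'(n)\mathsf L$ are within distance $Q^{-2}/8$ for $1\le n\le H$. Next, divide $[0,1)^d$ into half-open cubes of side $Q^{-C}$. Their images partition $\mathsf N/\mathsf L$ into $Q^{Cd}$ cells, each of diameter at most $Q^{-2}/8$, again by tameness.

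It follows that $\Phi(g(n)\mathsf L)$ is within $1/(4Q)$ of a number of modulus at most $Q$ that depends only on the cell containing $g'(n)\mathsf L$. So for some cell, the set $E$ of those $1\le n\le H$ for which $g'(n)\mathsf L$ lies in the cell satisfies
\[
|\E_{x\in G}F(x)\one_E(x)|\ge\tfrac14Q^{-Cd-2}\ge\exp(-\Lambda^{O(1)}).
\]

The set $E$ is determined by the arc, the dimensions of the $\mathsf N_i$, the structure constants, the rounded coordinates and the cell. There are at most $Q^{O(d^3)}(HQ)^{O(d)}$ choices for these data. We let $\mathcal N_s(\Lambda)$ be the family of all sets so obtained. Then $\log|\mathcal N_s(\Lambda)|\le\Lambda^{O(1)}\log M$, as required.
\end{proof}

\end{document}
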